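\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsmath, enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\newtheorem*{claim*}{Claim}
\newtheorem*{teo}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BA}{I\Delta_0+\Omega_1}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

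\title[Non-standard finite fields]{Rational points over non-standard finite fields in bounded arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the residue field of a non-standard prime in a model of $\BA$ is pseudofinite, which completes work of D'Aquino and Macintyre. Hence this theory proves every first-order sentence true in all prime fields. In place of the Riemann hypothesis for curves, we use the almost periodicity of convolutions with respect to a Keisler measure built from the weak pigeonhole principle. We also prove the law of quadratic reciprocity in $\BA$.
\end{abstract}

\maketitle

\section*{Introduction}

Ax showed \cite{jA68} that an infinite field satisfies all sentences true in every finite field if and only if it is perfect, has exactly one extension of each finite degree and is \emph{pseudo-algebraically closed} (in short PAC), meaning that every geometrically integral variety over it has a rational point. Such fields are called \emph{pseudofinite}. The first two conditions reflect elementary properties of finite fields. The third rests on Weil's proof of the Riemann hypothesis for curves, or on the later elementary proof of Stepanov and Bombieri \cite{eB74}. Macintyre \cite{aM82} established that Peano arithmetic suffices for all three: if $p$ is a non-standard prime of a model $M$, then the residue field $M/pM$ is pseudofinite.

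Much less is known when exponentiation is no longer total. The usual theory in this range is $\BA$, which has induction for bounded formulae and asserts that $x^{\lceil\log x\rceil}$ always exists. Its models need not code polynomials of degree $\sqrt p$, so Stepanov's method is not available. No way of counting definable subsets of $M/pM$ exactly is known, and to our knowledge even Fermat's little theorem is open there. What remains is the weak pigeonhole principle of Paris, Wilkie and Woods \cite{PWW88}. Berarducci and Intrigila \cite{BI91} used it to prove that the Legendre symbol is multiplicative and that every number is a sum of four squares. D'Aquino and Macintyre \cite{DM00} then proved that $M/pM$ has exactly one extension of each degree. Since this field has characteristic $0$, their work leaves one of Ax's conditions, which to our knowledge has stayed open:

\begin{question}
Is the residue field of a non-standard prime in a model of $\BA$ pseudo-algebraically closed?
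\end{question}

Model theory has its own way of solving equations without counting. Pillay, Scanlon and Wagner \cite{PSW98} solved $xy=z$ in any three principal generic types of a group with simple theory, and Martin-Pizarro and Pillay \cite{MPP04} used this to find points on hyperelliptic curves with generic moduli over supersimple fields. Building on Hrushovski's work \cite{eH12}, Martin-Pizarro and Palac\'in \cite{MPP} gave a version for groups with a definable measure satisfying Fubini. Their key observation \cite[Corollary 3.2]{MPP} is that the measure of $A\cap gB$ depends, for weakly random $g$, only on the coset of $g$ modulo the connected component. It is a qualitative form of the almost periodicity of Croot and Sisask \cite{CS10}. We will see that bounded arithmetic provides such a measure, and that this observation leads to a positive answer to the question (Theorem \ref{T:main}):

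\begin{teo}
Let $M$ be a model of $\BA$ and $K$ an infinite field whose universe is a bounded subset of $M$, with universe and operations defined by bounded formulae. Then $K$ is pseudofinite. In particular, so is $M/pM$ for every non-standard prime $p$.
\end{teo}

The proof gives the Lang--Weil estimate for varieties of standard complexity, up to an infinitesimal relative error. It does not give a square-root error term, and it says nothing about $I\Delta_0$ alone.

Almost periodicity by itself only governs three linear forms, so two further steps are needed. First, we apply it to all multiplicative derivatives of the quadratic character. This shows that the character is Gowers uniform, and yields points on hyperelliptic curves with rational branch points. Second, we attach to an arbitrary curve a zeta function $Z(t)$ whose coefficients are measures. If the curve has a rational point, then $(1-t)Z(t)$ is a polynomial, by Riemann--Roch. The inverse $1/Z(t)$ records the averages of the M\"obius function, which along a pencil of divisors is governed by a double cover of the line. Thus $1/Z(t)$ is a polynomial as well, and only two possibilities for $Z(t)$ are left.

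Several ingredients are borrowed. The Cauchy--Schwarz arguments are those of Gowers \cite{wG01}, and the passage from one uniformity norm to the previous one is in the spirit of Peluse's degree lowering \cite{sP19}. The rationality of $Z(t)$ follows Kapranov \cite{mK00}. Reading the M\"obius function off a discriminant goes back to Pellet, and was combined with Weil's bound by Carmon and Rudnick \cite{CR14}. The final twisting argument is Bombieri's \cite{eB74}.

Section \ref{S:Fubini} contains the construction of the measure, and Sections \ref{S:dim} to \ref{S:zeta} the proof of the Main Theorem. In a digression we prove quadratic reciprocity in $\BA$ (Theorem \ref{T:QR}). Section \ref{S:prov} draws consequences for provability and for propositional proofs. The reader is expected to know the basics of bounded arithmetic and of algebraic curves.

\section{Sampling and Fubini}\label{S:Fubini}

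We refer to \cite{HP93, jK95} for background. Fix a model $M$ of $\BA$, with standard part $\N$. The language may contain additional relation symbols, provided they are allowed in the induction scheme.

Write $[a]=\{x\in M \mid x<a\}$. A set is \emph{bounded} if it is a subset of some $[a]^n$, with $n$ in $\N$, defined by a $\Delta_0$-formula with parameters. A map or a family of sets is bounded if its graph is. We write $X\preceq X'$ if there is a bounded injection from $X$ to $X'$. A family of such relations holds \emph{uniformly} if the injections form a bounded family. Every non-empty bounded set has a least element, so choices can always be made uniformly.

Let $\Log(M)$ be the set of those $n$ for which $2^n$ exists. By $\Omega_1$, it is closed under multiplication. For $n$ in $\Log(M)$, the sequences of length $n$ in a bounded set $X$ form a bounded set $X^n$. We use freely the following consequences of bounded induction. Sums and products of $n$ terms have their usual properties, and the indices $i<n$ satisfying a bounded condition can be counted. A bounded map can be applied to each entry of a sequence, and a bounded self-map can be iterated $n$ times.

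\begin{fact}[\cite{PWW88}, see also {\cite[Section 11.2]{jK95}}]\label{F:WPHP}
There is no $a>0$ in $M$ with $[2a]\preceq[a]$.
\end{fact}

\begin{remark}\label{R:WPHP}
It follows that $[n+1]\times W\preceq [n]\times W$ fails for every non-empty bounded set $W$ and every $n\ge1$ in $\Log(M)$. Otherwise, take $n$-th powers. Since $(n+1)^n\ge 2n^n$, we get $[2]\times W'\preceq W'$ for $W'=([n]\times W)^n$. Iterating gives $[2^{h+1}]\preceq W'$ for every $h$ in $\Log(M)$, whereas $W'\preceq[2^h]$ for some such $h$.
\end{remark}

Approximate counting in bounded arithmetic has been developed in much greater generality by Je\v r\'abek \cite{eJ07, eJ09}. We give a short direct construction, adapted to the Fubini property. It combines Lautemann's covering argument \cite{cL83} with the symmetrization of Vapnik and Chervonenkis.

Fix a non-standard $\ell$ in $\Log(M)$ and set $m=\ell^2$.

\begin{definition}
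A bounded set $Y$ is \emph{moderate} if $Y\preceq[2^{c\ell}]$ for some $c$ in $\N$. A bounded family $(B_y)_{y\in Y}$ of subsets of a non-empty bounded set $V$ is \emph{negligible} if $Y$ is moderate and there are $c\geq 1$ in $\N$ and a non-empty bounded set $W$ such that
\[ [2^{\lfloor m/c\rfloor}]\times B_y\times W\preceq V\times W \quad\text{uniformly in $y$.}\]
\end{definition}

A family remains negligible if we multiply $V$ and all $B_y$ by a fixed non-empty bounded set, or take preimages under a bounded family of permutations of $V$ with moderate index set. Finitely many negligible families can be merged into one, by taking the product of the sets $W$.

\begin{lemma}\label{L:cover}
Finitely many negligible families never cover $V$.
\end{lemma}
\begin{proof}
Merge them, and choose for each $v$ in $V$ the least $y$ with $v$ in $B_y$. We obtain $[2^{\lfloor m/c\rfloor}]\times V\times W\preceq [2^{c'\ell}]\times V\times W$ with $c$ and $c'$ standard. Since $\lfloor m/c\rfloor>c'\ell$, this contradicts Remark \ref{R:WPHP}.
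\end{proof}

\begin{lemma}\label{L:Laut}
Let $V$ be a bounded abelian group with $V\preceq[2^h]$, and set $k=2h+1$. Given a bounded subset $S$ with complement $S'$, the group $V$ is covered by $k$ translates of $S$ or by $k$ translates of $S'$.
\end{lemma}
\begin{proof}
Assume neither holds. Send $(g_i)_{i<k}$ to $(x,(x-g_i)_{i<k})$, where $x$ is the least element outside all the sets $g_i+S$. This shows that $V^k\preceq V\times (S')^k$, and likewise $V^k\preceq V\times S^k$. A pair in $S\times S'$ can be listed in two orders, so $[2]\times S\times S'\preceq V^2$. Therefore
\[ [2^k]\times V^{2k}\preceq V^2\times([2]\times S\times S')^k\preceq [2^{2h}]\times V^{2k},\]
contradicting Remark \ref{R:WPHP}.
\end{proof}

Let now $G$ be a moderate abelian group. A \emph{sample} is an element of $V=G^m$. We may take $h=c\ell m$ in Lemma \ref{L:Laut}, with $c$ standard, so $k<2^\ell$. For a bounded subset $X$ of $G$ and a sample $s$, let $X(s)$ be the number of indices $i<m$ with $s_i$ in $X$.

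\begin{definition}
The \emph{median} $j(X)$ is the least $j\le m$ such that $k$ translates of $S_{\le j}=\{s \mid X(s)\le j\}$ cover $V$. The \emph{measure} $\mu_G(X)$ is the standard part of $j(X)/m$. For $e\geq 1$ in $\N$, a sample $s$ is \emph{$e$-good} for $X$ if $|X(s)-j(X)|<m/e$.
\end{definition}

For $j=j(X)$, Lemma \ref{L:Laut} shows that $k$ translates of $S_{\ge j}=\{s\mid X(s)\ge j\}$ cover $V$ as well. Along a bounded family of sets, the median is a bounded function and the relations
\begin{equation}\label{E:median}
V\preceq[k]\times S_{\le j}\quad\text{and}\quad V\preceq[k]\times S_{\ge j}
\end{equation}
hold uniformly.

\begin{prop}\label{P:good}
Let $(X_y)_{y\in Y}$ be a bounded family of subsets of $G$, with $Y$ moderate, and $e\ge1$ in $\N$. The samples which fail to be $e$-good for some $X_y$ are covered by two negligible families.
\end{prop}
\begin{proof}
All injections below will be uniform in $X=X_y$. Set $r=2e$, $d=\lceil m/e\rceil$ and $D=\{(s,t)\in V^2 \mid X(s)-X(t)\ge d\}$.

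\begin{claim*}
For some $c\geq1$ in $\N$, we have $[2^{\lfloor d/c\rfloor}r^m]\times D\preceq V\times V\times[r^m]$.
\end{claim*}
\begin{proof}[Proof of Claim]
Give a pair $(x,x')$ in $G^2$ the weight $w(x,x')=r+1_X(x)-1_X(x')$. The set of triples $(x,x',i)$ with $i<w(x,x')$ injects into $G^2\times[r]$: fix the triples with $i<r$ and send $(x,x',r)$ to $(x',x,r-1)$. Apply this injection in each of the $m$ coordinates. It remains to bound $\prod_i w(s_i,t_i)$ from below for $(s,t)$ in $D$. If $a$ factors equal $r+1$ and $b$ factors equal $r-1$, then $a-b\ge d$ and $b\le ed$. Hence the product is
\[ r^m(1+r^{-1})^{a-b}(1-r^{-2})^b\ge r^m\rho^d,\quad\text{where }\rho=(1+r^{-1})(1-r^{-2})^e .\]
Now $\rho\ge(1+\frac1r)(1-\frac1{2r})>1$ is a standard rational, so $\rho^c\ge2$ for some standard $c$.
\end{proof}

Let $j=j(X)$ and $B=\{s\mid X(s)\ge j+m/e\}$. Since $B\times S_{\le j}\subseteq D$, the Claim and \eqref{E:median} give
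\[ [2^{\lfloor d/c\rfloor}]\times B\times V\times[r^m]\preceq V\times\big([k]\times V\times [r^m]\big).\]
As $2^{\lfloor d/c\rfloor}\ge k\,2^{\lfloor m/(2ec)\rfloor}$, the sets $B$ form a negligible family, with $W=[k]\times V\times[r^m]$. The samples with $X(s)\le j-m/e$ are treated in the same way, using $S_{\ge j}$.
\end{proof}

A complex-valued function on a bounded set is \emph{definable} if it is a uniform limit of finite linear combinations of characteristic functions of bounded sets. Definable functions are closed under products, conjugation and composition with bounded maps. They can be integrated against any finitely additive finite measure, and the Cauchy--Schwarz inequality holds.

\begin{theorem}\label{T:measure}
Let $G$ and $H$ be moderate abelian groups.
\begin{enumerate}[(a)]
\item The map $\mu_G$ is a finitely additive probability measure on the bounded subsets of $G$.
\item For a bounded subset $Z$ of $G\times H$, with fibers $Z^y\subseteq G$, the function $y\mapsto\mu_G(Z^y)$ is definable and $\mu_{G\times H}(Z)=\int\mu_G(Z^y)\,d\mu_H$.
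\item If there is a bounded bijection between the subsets $X$ and $X'$ of $G$, then $\mu_G(X)=\mu_G(X')$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma \ref{L:cover} and Proposition \ref{P:good}, any finitely many sets have a common $e$-good sample, for every $e$. This yields (a), and shows that $\mu_G$ does not depend on the choice of $h$.

For (b), fix $n\geq1$ in $\N$ and partition $H$ into the bounded sets $Y_0,\ldots,Y_n$, where $y$ lies in $Y_u$ if $\lfloor n\,j(Z^y)/m\rfloor=u$. On $Y_u$ we have $|\mu_G(Z^y)-u/n|\le1/n$, which proves definability. By Lemma \ref{L:cover} and Proposition \ref{P:good}, there is a pair $(s,t)$ in $G^m\times H^m$ such that:
\begin{itemize}
\item for each cyclic shift $t'$ of $t$, the sample $(s,t')$ is $e$-good for $Z$;
\item the sample $s$ is $e$-good for every $Z^y$;
\item the sample $t$ is $e$-good for every $Y_u$.
\end{itemize}
Let $\alpha$ be the standard part of the proportion of pairs $(i,i')$ with $(s_i,t_{i'})$ in $Z$. Summing over the shifts, we see that $\alpha$ is within $1/e$ of $\mu_{G\times H}(Z)$. Summing first over $i$, we see that $\alpha$ is within $1/e+1/n+(n+1)/e$ of $\sum_u\frac un\mu_H(Y_u)$, which is within $1/n$ of the integral. Let $e$, and then $n$, tend to infinity.

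For (c), consider first a bounded permutation $\pi$ of $G$. There is a sample $s$ which is $e$-good for $X$ and such that $\pi(s)$ is $e$-good for $\pi(X)$. Thus $\mu_G(\pi(X))=\mu_G(X)$. In general, a bijection from $X$ to $X'$ gives an involution of $G\times\Z/2\Z$ exchanging $X\times\{0\}$ and $X'\times\{1\}$. By (b), these sets have measures $\mu_G(X)/2$ and $\mu_G(X')/2$.
\end{proof}

We have thus reached the setting of \cite{MPP}: a group with a translation-invariant definable measure satisfying Fubini.

\section{Dimension and Galois groups}\label{S:dim}

{\bf From now on, $K$ is an infinite field with bounded universe and operations, and $\ell$ is chosen so that $K$ is moderate. Except in the digression, all integers are standard.}

\medskip

Every subset of $K^n$ definable with parameters in the language of rings is bounded. We write $\E$ for the integral over $K^n$. By Theorem \ref{T:measure}, the order of integration may be changed, and every bounded bijection between sets of measure $1$ is a valid change of variables.

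\begin{definition}
A bounded set $X$ has \emph{dimension at most $d$} if $X\preceq[c]\times K^d$ for some $c$ in $\N$. In that case, we let $\mu_d(X)$ be the sum of the measures of the $c$ slices of its image.
\end{definition}

\begin{remark}\label{R:dim}
By Theorem \ref{T:measure}\,(c), the value $\mu_d(X)$ does not depend on the injection. It is additive and invariant under bounded bijections, and Fubini holds for the product of two such sets. We note three consequences.
\begin{enumerate}[(a)]
\item Let $f\colon X\to Y$ be a bounded map with fibers of size at most $c$, where $Y$ has dimension at most $d$. Ordering the fibers shows that $X$ has dimension at most $d$ and that $\mu_d(X)=\int_Y|f^{-1}(y)|\,d\mu_d$.
\item Sets of dimension at most $d-1$ are $\mu_d$-null, since $K^{d-1}\times\{0\}$ has infinitely many disjoint translates.
\item For a quasi-projective variety $V$ of dimension $d$, the set $V(K)$ has dimension at most $d$, by Noether normalization. Subvarieties of smaller dimension are null, so $\mu_d(V(K))$ is a birational invariant.
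\end{enumerate}
\end{remark}

For residue fields, the next result is the theorem of D'Aquino and Macintyre \cite{DM00}. The proof by counting follows an argument of Scanlon, see \cite[Theorem 5.18]{MS08}.

\begin{prop}\label{P:quasi}
The field $K$ is perfect and has exactly one extension of each degree.
\end{prop}
\begin{proof}
In characteristic $p>0$, the additive subgroup of $p$-th powers is in bounded bijection with $K$. It has measure $1$, and hence index $1$.

Let $A$ be an \'etale $K$-algebra of dimension $n$. Its generators are the elements whose characteristic polynomial has non-zero discriminant, so they have measure $1$ in $A\cong K^n$. Each monic $f$ with $K[T]/(f)\cong A$ is the characteristic polynomial of exactly $|\Aut A|$ generators. Thus these polynomials form a subset of $K^n$ of measure $1/|\Aut A|\ge1/n!$. It follows that there are finitely many such $A$ up to isomorphism, and that $\sum_A1/|\Aut A|=1$.

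Let $a_j$ be the number of extensions of degree $j$ inside an algebraic closure $\bar K$. A field $L$ of degree $j$ has $j/|\Aut L|$ copies in $\bar K$. Decomposing \'etale algebras into fields, we obtain
\[ \exp\Big(\sum_{j\ge1}a_j\frac{t^j}j\Big)=\sum_A\frac{t^{\dim A}}{|\Aut A|}=\frac1{1-t},\]
so $a_j=1$ for all $j$.
\end{proof}

Consequently $\Gal(\bar K/K)\cong\hat\Z$. Fix a topological generator $\sigma$ and let $K_n$ be the extension of degree $n$. It is a moderate field with universe $K^n$, so all our results about $K$ apply to $K_n$ too.

If the characteristic is not $2$, the squares have index $2$ in $K^\times$. We denote the corresponding character by $\chi$, and set $\chi(0)=1$. In characteristic $2$, the elements $x^2+x$ form an additive subgroup of index $2$, whose character we denote by $\psi$. Both $\chi$ and $\psi$ have mean $0$.

\section{On almost periods and solutions of $y^2=f(x)$}\label{S:chars}

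By a \emph{definable character} we mean a homomorphism from $(K,+)$ to the unit circle which is a definable function. A non-trivial one has mean $0$, by translation invariance. The observation of \cite[Corollary 3.2]{MPP} says that a convolution is, almost everywhere, a function on the compact quotient of $K$ by its connected component. It is therefore determined by its Fourier coefficients at definable characters. We need it in the following form, for which we include a direct proof.

\begin{lemma}\label{L:ap}
Let $g$ be a real definable function on $K$ with $\E\, g\gamma=0$ for every non-trivial definable character $\gamma$. Then
\[ \E_u\big|\E_x\,g(x)g(x+u)-(\E g)^2\big|^2=0.\]
\end{lemma}
\begin{proof}
Subtracting the mean, we may assume that $g$ is orthogonal to all definable characters. Let $\mathcal H$ be the Hilbert space obtained from the definable functions with $\langle f,f'\rangle=\E f\bar{f'}$. The translations $\tau_uf(x)=f(x-u)$ are commuting unitary operators. For $f$ in $\mathcal H$, set $Tf(u)=\langle f,\tau_ug\rangle$. This function is definable, by Theorem \ref{T:measure}\,(b) and uniform approximation. It suffices to show that $T=0$.

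Bessel's inequality gives $\sum_i\|Tf_i\|^2\le\|g\|^2$ for every finite orthonormal family $(f_i)$, so $T$ is compact. It commutes with translations. If $T\ne0$, then $T^*T$ has a finite-dimensional eigenspace with non-zero eigenvalue, which contains a common eigenvector $f$ of the translations. Write $\tau_{-u}f=\gamma(u)f$. Then $Tf=\langle f,g\rangle\gamma$ is non-zero, so $\gamma$ is a definable character and $\langle Tf,\gamma\rangle\ne0$. On the other hand, Fubini gives $\langle Tf,\gamma\rangle=\langle f,\gamma\rangle\langle\gamma,g\rangle$, first for definable $f$ and then for all $f$ by continuity. The last factor vanishes, which is a contradiction.
\end{proof}

Write $\Delta_vF(z)=F(z+v)\overline{F(z)}$. For a definable function $f$ on $K$ of modulus $1$, set
\[ U_r(f)=\E_{h\in K^r}\E_x\,\Delta_{h_1}\cdots\Delta_{h_r}f(x),\]
which is the $2^r$-th power of its Gowers norm.

\begin{lemma}\label{L:CS}
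Let $r\geq1$.
\begin{enumerate}[(a)]
\item For a definable function $F$ on $K^2$ and vectors $v_1,\ldots,v_r$,
\[ |\E F|^{2^r}\le\E_{h\in K^r}\E_z\,\Delta_{h_1v_1}\cdots\Delta_{h_rv_r}F(z).\]
\item Let $l_0,\ldots,l_r$ be non-zero linear forms on $K^2$, with $l_0$ not proportional to any other. For definable functions $f_i$ of modulus $1$,
\[ \Big|\E_z\prod_if_i(l_i(z))\Big|^{2^r}\le U_r(f_0).\]
\end{enumerate}
\end{lemma}
\begin{proof}
We have $|\E F|^2\le\E_z|\E_hF(z+hv)|^2=\E_h\E_z\Delta_{hv}F(z)$. Iterating with Cauchy--Schwarz gives (a). For (b), choose $v_i$ with $l_i(v_i)=0$ and $l_0(v_i)=1$. The difference in direction $v_i$ removes the factor $f_i$.
\end{proof}

We adopt the convention $1/0=0$.

\begin{lemma}\label{L:inverse}
If $\gamma$ is a non-trivial definable character, then $f(x)=\gamma(1/x)$ satisfies $U_r(f)=0$ for all $r\ge1$.
\end{lemma}
\begin{proof}
We have $U_r(f)=\E_{x,h}\gamma(R(x,h))$, where
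\[ R(x,h)=\sum_{\omega\in\{0,1\}^r}\frac{(-1)^{r-|\omega|}}{x+\omega\cdot h}.\]
This rational function has a pole along $x=0$, so it is non-zero outside a null set. It is homogeneous of degree $-1$. Rescaling $(x,h)$ and averaging over the scale yields $U_r(f)=\E_{x,h}\E_\lambda\gamma(\lambda R(x,h))=0$.
\end{proof}

\begin{prop}\label{P:uniform}
If the characteristic is not $2$, then $U_r(\chi)=0$ for all $r\ge1$.
\end{prop}
\begin{proof}
For $r\ge0$ and $h$ in $K^r$, the function $g_h=\Delta_{h_1}\cdots\Delta_{h_r}\chi$ has the form $\prod_i\chi(x+a_i)$. Let $\gamma$ be a non-trivial definable character and set $f(x)=\chi(x)\chi(x+1)$. Substituting $(x,u)=(y/t,1/t)$ and using $\chi(t)^2=1$, we get
\[ |\E\,g_h\gamma|^2=\E_{x,u}\,g_h(x)g_h(x+u)\gamma(u)=\E_{y,t}\,\gamma(1/t)\prod_if(y+a_it).\]
The right-hand side vanishes, by Lemma \ref{L:CS}\,(b) with $l_0=t$ and Lemma \ref{L:inverse}. Thus Lemma \ref{L:ap} applies to every $g_h$, and
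\[ U_{r+2}(\chi)=\E_h\E_u(\E_x\Delta_ug_h(x))^2=\E_h(\E g_h)^4\le\E_h(\E g_h)^2=U_{r+1}(\chi).\]
All these values are non-negative and $U_1(\chi)=(\E\chi)^2=0$, as desired.
\end{proof}

Characteristic $2$ does not arise for residue fields, and is needed only for the general form of the Main Theorem. As $K$ is perfect and $\psi(z^2)=\psi(z)$, a polynomial $Q=\sum b_jy^j$ satisfies $\psi(Q(y))=\psi(Q^\circ(y))$, where
\[ Q^\circ=b_0+\sum_{j\text{ odd}}\Big(\sum_{e\ge0}b_{2^ej}^{1/2^e}\Big)y^j .\]

\begin{lemma}\label{L:Weyl}
In characteristic $2$, every polynomial $P$ of odd degree $d$ satisfies $\E\,\psi(P(y))=0$.
\end{lemma}
\begin{proof}
We use induction on $d$, the case $d=1$ being clear. Let $d\ge3$ and write $Q_h(y)=P(y+h)+P(y)=\sum_{j<d}b_j(h)y^j$. Each $b_j$ has degree at most $d-j$, and $b_1(h)=P'(h)+P'(0)$ has degree exactly $d-1$. So the linear coefficient of $Q_h^\circ$, raised to a large power of $2$, is a non-zero polynomial in $h$. For all but finitely many $h$, the polynomial $Q_h^\circ$ therefore has odd degree less than $d$. Hence $|\E\,\psi(P(y))|^2=\E_h\E_y\psi(Q_h^\circ(y))=0$.
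\end{proof}

\begin{theorem}\label{T:split}\mbox{}
\begin{enumerate}[(a)]
\item If the characteristic is not $2$ and $f$ is a non-constant polynomial with simple roots, all in $K$, then $\E\,\chi(f(x))=0$.
\item If the characteristic is $2$ and $f$ is a rational function with all poles in $\PP^1(K)$, not of the form $q^2+q+c$ with $q$ in $K(x)$ and $c$ in $K$, then $\E\,\psi(f(x))=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (a), let $a_1,\ldots,a_d$ be the roots. Replacing $x$ with $x/y$ gives
\[ \E\,\chi(f(x))=\pm\,\E_{x,y}\,\chi(y)^d\prod_i\chi(x-a_iy).\]
This vanishes by Lemma \ref{L:CS}\,(b), with $l_0=x-a_1y$, and Proposition \ref{P:uniform}.

For (b), apply a M\"obius transformation so that $\infty$ is not a pole, and write $f=c+\sum_if_i(1/(x-a_i))$ for polynomials $f_i$ without constant term. We may replace each $f_i$ with $f_i^\circ$. By the hypothesis on $f$, one of these is non-zero. Say $f_1$ has odd degree $d$ and, after a translation, $a_1=0$. Replacing $x$ with $x/y$, we must show that
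\[ \E_{x,y}\prod_i\psi\Big(f_i\Big(\frac y{x-a_iy}\Big)\Big)=0.\]
Along the direction $(a_i,1)$, the argument of the $i$-th factor is a polynomial, so finitely many differences in this direction remove that factor. Do this for all $i\ne1$. By Lemma \ref{L:CS}\,(a), it suffices to show that
\[ \E_{x,h}\E_y\,\psi\Big(\sum_{\omega\in\{0,1\}^r}f_1\Big(\frac{y+\sum_j\omega_jh_j}{x+\sum_j\omega_jb_jh_j}\Big)\Big)=0,\]
where $r\ge0$ and all $b_j$ are non-zero. The argument of $\psi$ is a polynomial in $y$ of degree at most $d$. Its coefficient of $y^d$ is a rational function of $(x,h)$ with a pole along $x=0$, so it is non-zero outside a null set. We conclude by Lemma \ref{L:Weyl}.
\end{proof}

\section*{A digression: quadratic reciprocity}

The Main Theorem does not say which pseudofinite field occurs for a given prime $p$. The first issue of this kind is quadratic reciprocity. Je\v r\'abek \cite{eJ10} proved it from a counting principle modulo $2$, and D'Aquino and Macintyre \cite{DM07} developed quadratic forms in $\BA$ with Gauss's second proof in view. We know of no proof in $\BA$ itself, so we point out that Gauss's first proof, in Tate's arrangement \cite[\S11]{jM71}, can be carried out there. Its only use of large numbers is a comparison of factorials. We replace it with an injection, as was done in \cite{PWW88} for the infinitude of primes.

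Here numbers range over the ring $M\cup -M$, in which prime factorizations exist and are coded. The symbol $\leg ap$ is $1$ or $-1$ according to whether the unit $a$ is a square modulo the odd prime $p$. The squares have index $2$, by \cite{BI91} or Proposition \ref{P:quasi}, so the symbol is multiplicative.

\begin{lemma}\label{L:Gauss}
A non-standard prime $p\equiv1\pmod8$ is a non-square modulo some odd prime $q<p$.
\end{lemma}
\begin{proof}
Assume otherwise. By Hensel lifting, which is a bounded induction, $p$ has a least square root $x_d$ modulo each prime power $d<p$.

Let $b$ be the binary length of $p$ and $\Lambda=2b+3$. For a prime $q$, set $w(q)=\lfloor\log_2q^\Lambda\rfloor$, and extend $w$ by $w(nn')=w(n)+w(n')$. Then
\begin{equation}\label{E:log}
n^{\Lambda-1}\le2^{w(n)}\le n^\Lambda .
\end{equation}
Let $T(n)$ be the set of pairs $(d,t)$ such that $d>1$ is a power of a prime $q$, with $d\mid n$ and $t<w(q)$. It is uniformly in bijection with $[w(n)]$. Set $N=(p-1)/2$ and
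\[ A=\bigsqcup_{1\le n\le2N}\{(d,t)\in T(n)\mid d\ne2\},\qquad B=\bigsqcup_{1\le x\le N}T(|x^2-p|).\]
Given $(n,d,t)$ in $A$, let $x$ be the $(n/d)$-th integer in the interval $[-N,N]$ congruent to $x_d$ modulo $d$. It exists because $n\le2N$. Since $x$ is prime to $d$ and $d\ne2$, we have $x\not\equiv-x\pmod d$. Thus $(n,d,t)\mapsto(|x|,d,t)$ is an injection from $A$ to $B$.

Group the indices $n=2x-1$ and $n=2x$ of $A$. The part of $A$ indexed by $x$ then has $\alpha(x)=w(x(2x-1))$ elements, and that of $B$ has $\beta(x)=w(|x^2-p|)$ elements. By \eqref{E:log}, we have $\beta(x)\le L=2b\Lambda$. If $x^2>p$, then $x(2x-1)\ge2(x^2-p)$, so \eqref{E:log} gives $\alpha(x)\ge\beta(x)+\Lambda-1-2b=\beta(x)+2$. Adding $L-\beta(x)$ new elements to both parts for each $x$, we obtain
\[ [L+2]\times[N-\lfloor\sqrt p\rfloor]\preceq[L]\times[N].\]
Since $p$ is non-standard, $N\ge(L+2)\lfloor\sqrt p\rfloor$. Hence $[L+1]\times[N]\preceq[L]\times[N]$, contradicting Remark \ref{R:WPHP}.
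\end{proof}

\begin{theorem}\label{T:QR}
The theory $\BA$ proves the law of quadratic reciprocity and both supplementary laws.
\end{theorem}
\begin{proof}
We define Hilbert symbols of non-zero numbers by the usual formulae \cite[Chapter III]{jS73}. For a prime $q$, write $a=q^\alpha u$ and $b=q^\beta v$ with $u$ and $v$ prime to $q$, and set
\begin{align*}
(a,b)_q&=\leg{-1}q^{\alpha\beta}\leg uq^\beta\leg vq^\alpha\quad\text{for odd $q$},\\
(a,b)_2&=(-1)^{\frac{u-1}2\frac{v-1}2+\alpha\frac{v^2-1}8+\beta\frac{u^2-1}8}.
\end{align*}
Set $(a,b)_\infty=-1$ if both numbers are negative, and $1$ otherwise. These symbols are symmetric and bimultiplicative.

They are all trivial when $a+b$ is a square. This is clear at $\infty$. At a prime $q$, assume $\alpha\le\beta$. For odd $q$, if $\alpha<\beta$, then $\alpha$ is even and $u$ is a square modulo $q$. If $\alpha=\beta$ is odd, then $u\equiv-v\pmod q$, and if $\alpha=\beta$ is even there is nothing to check. For $q=2$, divide by a power of $4$ so that $\alpha\le1$. If $\beta\ge\alpha+3$, then $\alpha=0$ and $u\equiv1\pmod8$. Otherwise, reduction modulo the standard powers of $2$ brings us to the classical statement in $\Z_2$.

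Let $c(a,b)$ be the product of the symbols at $\infty$ and at the primes dividing $2ab$. The laws to be proved say that $c(p,b)=1$ whenever $p$ is prime and $b$ is $-1$ or a prime at most $p$. Let $p$ be the least counterexample, which is non-standard. By bimultiplicativity, $c$ is trivial on products of non-zero numbers of absolute value less than $p$.

Given $0<|b|,|b'|<p$, write $bb'=r+pa$ with $0<r<p$, so $|a|<p$. If $a\ne0$, the identity $rbb'+pabb'=(bb')^2$ gives $c(rbb',pabb')=1$, and hence $c(rbb',p)=1$. If $a=0$, the latter holds because $rbb'$ is a square. Thus $b\mapsto c(p,b)$, for $0<|b|<p$, induces a homomorphism from $(M/pM)^\times$ to $\{\pm1\}$. It is non-trivial, by the choice of $p$ and since $c(p,p)=c(p,-1)$. So it equals $\leg bp=(p,b)_p$, and the product of the remaining symbols of $(p,b)$ is $1$. Taking $b=-1$ and $b=2$ shows that $p\equiv1\pmod8$. Taking for $b$ an odd prime $q<p$ shows that $\leg pq=1$. This contradicts Lemma \ref{L:Gauss}.
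\end{proof}

\section{The zeta function revisited}\label{S:zeta}

We return to the field $K$. A \emph{curve} is smooth, projective and geometrically integral over $K$. For a curve $C$, set
\[ N_j=\mu_j(C(K_j))\quad\text{and}\quad Z(t)=\exp\Big(\sum_{j\ge1}N_j\frac{t^j}j\Big).\]
The $K$-points of the symmetric power $C^{(n)}$ are the effective $K$-rational divisors of degree $n$. If $D$ is reduced, let $\sgn D$ be the sign of the permutation induced by $\sigma$ on its geometric points. Otherwise set $\sgn D=0$.

\begin{lemma}\label{L:Euler}
The coefficient of $t^n$ in $Z(t)$ is $\mu_n(C^{(n)}(K))$, and its coefficient in $1/Z(t)$ is $(-1)^n\int_{C^{(n)}(K)}\sgn\,d\mu_n$.
\end{lemma}
\begin{proof}
The non-reduced divisors form a null set. Fix integers $n_j$ with $\sum jn_j=n$. Summing the conjugates of each entry gives a bounded map from $\prod_jC(K_j)^{n_j}$ to $C^{(n)}(K)$, with fibers of size at most $n^n$. A reduced divisor has $\prod_jj^{n_j}n_j!$ preimages if it has $n_j$ orbits of size $j$ for each $j$, and none otherwise. By Remark \ref{R:dim}, the divisors of this type form a bounded set of measure $\prod_j(N_j/j)^{n_j}/n_j!$. Their sign is $(-1)^{n-\sum n_j}$. Summing over all types gives both formulae.
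\end{proof}

\begin{fact}[\cite{rS63}, {\cite[\S5]{jM86}}]\label{F:Abel}
Let $C$ be a curve of genus $g$ with a rational point, and $J$ its Jacobian. For $n\ge2g$, the Abel map $C^{(n)}\to J$ is a Zariski locally trivial bundle with fiber $\PP^{n-g}$. The fiber over a point of $J(K)$ is the complete linear system $|L|$ of a line bundle $L$ of degree $n$ defined over $K$.
\end{fact}

By Remark \ref{R:dim}, we may thus integrate over $C^{(n)}(K)$ by integrating first over each $|L|$, which has measure $1$, and then over $J(K)$. In particular, $\mu_n(C^{(n)}(K))=\mu_g(J(K))$ for all large $n$.

\begin{cor}\label{C:rational}
If $C$ has a rational point, then $(1-t)Z(t)$ is a polynomial. Hence there are finitely many complex numbers $\beta_i$ with $N_j=1-\sum_i\beta_i^j$ for all $j$. \qed
\end{cor}

This allows us to remove the rationality assumptions of Theorem \ref{T:split}.

\begin{prop}\label{P:double}
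If a curve $H$ has a separable morphism of degree $2$ to $\PP^1$, then $\mu_1(H(K))=1$.
\end{prop}
\begin{proof}
The curve is birational to $y^2=f(x)$ with $f$ squarefree and non-constant or, in characteristic $2$, to $y^2+y=f(x)$. Accordingly, $N_1$ equals $1+\E\,\chi(f(x))$ or $1+\E\,\psi(f(x))$. Choose $s$ such that $K_s$ contains the zeros and poles of $f$. Since $H$ is geometrically integral, Theorem \ref{T:split} applies over each $K_{sn}$ and gives $N_{sn}=1$.

If $H$ has a rational point, then $\sum_i\beta_i^{sn}=0$ for all $n\ge1$, by Corollary \ref{C:rational}. So all $\beta_i$ vanish and $N_1=1$. If $H$ has no rational point, then $N_1=0$. The same alternative holds for the quadratic twist $H'$, obtained by multiplying $f$ by a non-square, or by adding to $f$ a constant on which $\psi$ is $-1$. Since $\mu_1(H(K))+\mu_1(H'(K))=2$, both measures equal $1$.
\end{proof}

\begin{prop}\label{P:Mobius}
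If $C$ has a rational point, then $1/Z(t)$ is a polynomial.
\end{prop}
\begin{proof}
By Lemma \ref{L:Euler} and Fact \ref{F:Abel}, it suffices to show that $\sgn$ has mean $0$ on $|L|$ whenever $L$ has degree $n\ge2g+3$. Equivalently, $\sgn(\dv s)$ must have mean $0$ as $s$ runs through the $K$-vector space $H^0(C,L)$.

Let $P$ be a rational point. The bundle $L(-2P)$ is very ample and $K$ is infinite. By Bertini's theorem, $|L(-2P)|$ contains a reduced $K$-rational divisor $D$ avoiding $P$. Choose a section $s_0$ of $L$ with divisor $2P+D$. Since $L$ has no base points, every section $s$ outside a null set is non-zero at all geometric points of $2P+D$. For such $s$, the morphism $\varphi=-s/s_0$ from $C$ to $\PP^1$ has degree $n$, with
\[ \varphi^*(t)=\dv(s+ts_0)\quad\text{and}\quad\varphi^*(\infty)=2P+D.\]
It is separable, being unramified along $D$. Over the completion $\bar K((1/t))$, the cover splits into one separable quadratic field extension and $n-2$ trivial ones. Hence its geometric monodromy group contains a transposition.

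In the Galois closure of $K(C)/K(t)$, consider the fixed field of the even permutations. By the above, it is a quadratic extension of $K(t)$ which remains a field over $\bar K$, so it is the function field of a curve $H$. For all but finitely many $t$ in $K$, there are exactly $1+\sgn\varphi^*(t)$ rational points of $H$ above $t$. Proposition \ref{P:double} gives $\E_t\sgn(\dv(s+ts_0))=0$. Averaging over $s$ and using translation invariance, we conclude that $\E_s\sgn(\dv s)=0$.
\end{proof}

\begin{theorem}\label{T:main}
Every geometrically integral quasi-projective variety $V$ of dimension $d$ over $K$ satisfies $\mu_d(V(K))=1$. In particular, the field $K$ is pseudofinite.
\end{theorem}
\begin{proof}
Consider first a curve $C$.

\begin{claim*}
The measure $\mu_1(C(K))$ is $0$ or $1$.
\end{claim*}
\begin{proof}[Proof of Claim]
We may assume that $C$ has a rational point. Then $(1-t)Z(t)$ and $1/Z(t)$ are polynomials with constant term $1$, and their product is $1-t$. So $Z(t)$ is either $1$ or $1/(1-t)$.
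\end{proof}

Choose a separating element $x$ of $K(C)$. Let $\Omega$ be the compositum of $\bar K$ with the Galois closure of $K(C)/K(x)$, and set $G=\Gal(\Omega/\bar K(x))$. The generator $\sigma$ has $|G|$ lifts $\tau$ to $\Gal(\Omega/K(x))$. The closed subgroup generated by $\tau$ maps isomorphically onto $\hat\Z$. So the fixed field of $\tau$ is the function field of a curve $C_\tau$, whose rational points are the places of $\Omega/\bar K$ fixed by $\tau$.

For all but finitely many $a$ in $K$, the group $G$ acts simply transitively on the places above $x=a$. Each of them is then fixed by exactly one lift $\tau$. Integrating over $a$, we obtain
\[ \sum_\tau\mu_1(C_\tau(K))=|G|.\]
By the Claim, every summand is $1$. Since $C$ is geometrically integral, some lift $\tau$ fixes $K(C)$, and gives a finite morphism $C_\tau\to C$. Thus $C(K)$ has positive measure, which must be $1$.

This settles the case $d=1$ by birational invariance, and $d=0$ is trivial. For $d\ge2$, shrink $V$ so that it has an \'etale morphism to $\mathbb A^d$, and let $F(y)$ be the number of rational points above $y$. Then
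\[ \mu_d(V(K))=\E F=\E_{a,b\in K^d}\,\E_t\,F(a+tb).\]
By Bertini's irreducibility theorem \cite[\S I.6]{jJ83}, the preimage in $V$ of the line $a+tb$ is smooth and geometrically irreducible of dimension $1$, for all $(a,b)$ outside a proper closed subset. For these pairs the inner mean is $1$, so $\mu_d(V(K))=1$.

Hence $K$ is PAC. By Proposition \ref{P:quasi} and Ax's theorem, it is pseudofinite.
\end{proof}

\section{Provable properties of finite fields}\label{S:prov}

For a sentence $\varphi$ in the language of rings, the statement that $\varphi$ holds modulo $p$ is a bounded formula in $p$.

\begin{cor}
A sentence $\varphi$ holds in every finite prime field if and only if $\BA$ proves that $\varphi$ holds modulo every prime.
\end{cor}
\begin{proof}
Assume that $\varphi$ holds in every finite prime field, and let $p$ be a prime of a model $M$. There is nothing to show if $p$ is standard. Otherwise $M/pM$ is pseudofinite of characteristic $0$, by Theorem \ref{T:main}. By \cite{jA68}, it is elementarily equivalent to an ultraproduct of finite prime fields, so it satisfies $\varphi$. We conclude by the completeness theorem. The converse holds because $\N$ is a model.
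\end{proof}

We never used that the operations of $K$ come from arithmetic, so they may be given by new relation symbols. Let $\varphi_n$ be the propositional formula, with one variable for each entry of two ternary relations on $\{0,\ldots,n-1\}$, stating that if these relations are the addition and multiplication of a field, then this field satisfies $\varphi$.

\begin{cor}
If $\varphi$ holds in every finite field, then the tautologies $\varphi_n$ have Frege proofs of constant depth and size $2^{(\log n)^{O(1)}}$.
\end{cor}
\begin{proof}
Add two ternary relation symbols to the language. In any model, a field which they define on an interval $[n]$ is finite or pseudofinite, so it satisfies $\varphi$. The corresponding bounded statement is therefore provable in $\BA$ for the enlarged language. The translation of Paris and Wilkie \cite{PW85}, \cite[Section 9.1]{jK95} turns such a proof into propositional proofs of the stated depth and size.
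\end{proof}

The axiom $\Omega_1$ was used for the weak pigeonhole principle and for coding samples, and we do not see how to avoid it.

\begin{question}
Is the residue field of a non-standard prime in a model of $I\Delta_0$ pseudofinite?
\end{question}

\end{document}
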